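\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\bX}{\mathbf X}
\newcommand{\fSh}{\mathfrak{Sh}}
\newcommand{\Wein}{\mathcal W\mathrm{ein}^{\diamond}}
\newcommand{\Weincrit}{\mathcal W\mathrm{ein}^{\diamond}_{\mathsf{crit}}}
\newcommand{\msh}{\mu\mathrm{sh}}
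\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Real}{Real}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Stabilization and classification in symplectic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the microlocal wrapped category over the sphere spectrum determines a stably framed Weinstein sector, up to stabilization and flexible handles. The geometric input is a stable classification of Legendrians. Two closed Legendrians in $\R^{2n+1}$ become contactomorphic after multiplying by a Euclidean space, respecting their parametrizations, if and only if they are regularly homotopic and their categories of sheaves of spectra are equivalent compatibly with microlocalization. Both results follow from an h-principle that realizes functors between sheaf categories by contact embeddings. As an application, a framed sector whose category has a set $P$ of primes inverted agrees with its $P$-flexibilization, up to stabilization and flexible handles.
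\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Lazarev, Sylvan and Tanaka \cite{LST,LST2} study Weinstein sectors through two $\infty$-categories,
\[
\Wein\longrightarrow\Weincrit .
\]
The first identifies a sector $X$ with its stabilizations $X\times T^*D^k$, and the second also inverts subcritical handle attachments. The wrapped Fukaya category survives both operations. This paper asks how much else does.

Our main result is that for stably framed sectors nothing else does, provided we take coefficients in the sphere spectrum and allow loose handles along with subcritical ones (Theorem~\ref{thm:main}). We assume no geometric relation between the two sectors being compared. An abstract equivalence of categories is enough, and the embeddings are built from it. The same method classifies Legendrian submanifolds of $\R^{2n+1}$ up to stable contactomorphism, with no handles attached at all (Theorems~\ref{thm:closed} and~\ref{thm:disks}).

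\subsection{Background and motivation}

\subsubsection{Stable classification in classical topology}
Mazur \cite{Ma} proved that closed manifolds $M_0$ and $M_1$ of the same dimension are tangentially homotopy equivalent if and only if $M_0\times\R^k$ and $M_1\times\R^k$ are diffeomorphic for some $k$. The proof has three steps.
\begin{enumerate}
\item[(T1)] \textbf{Existence:} A tangential map is stably realized by an open embedding.
\item[(T2)] \textbf{Uniqueness:} Homotopic maps give stably isotopic embeddings.
\item[(T3)] \textbf{Back and forth:} Embeddings that are inverse up to isotopy yield a diffeomorphism.
\end{enumerate}
The third step is formal, and works in contact geometry. We prove contact versions of the first two, with functors between sheaf categories in place of maps.

\subsubsection{Flexibility in symplectic geometry}
Loose Legendrians \cite{Mu} and flexible Weinstein manifolds \cite{CE} are classified by formal data, and their categories vanish. When the category does not vanish, much less is known about passing from algebra to geometry. Abouzaid--Seidel \cite{AS} and Lazarev--Sylvan \cite{LS} realized the inversion of a set $P$ of primes geometrically. Lazarev \cite{La} related changes of generators of the wrapped category to handle slides and flexible handles. In \cite{LST} it is shown that two particular constructions with the same category, $X[P^{-1}]$ and $X\times T^*D^n[P^{-1}]$, are equivalent in $\Weincrit$. That paper also conjectures that $P$-flexibilization is the universal way to localize wrapped invariants, including their spectral versions.

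\subsubsection{Toward a classification}
The closest precedent for our method is the theorem of Courte and Shende \cite{CS} that a generating function is determined by its sheaf of spectra together with formal data. A generating function presents a Legendrian as a slice of a stabilized zero section. We replace the zero section by an arbitrary Legendrian $Y$, and a single sheaf by a functor out of the sheaf category of $Y$. For the zero section, their theorem is stronger than ours, since it describes the whole space of generating functions over any base. The new difficulty for general $Y$ is that a morphism in its category becomes geometrically visible only after wrapping.

\subsection{The spectral wrapped category determines the sector}
A sector is \emph{framed} if its tangent bundle is given a stable complex trivialization. We present a framed Weinstein sector $X$ as a Weinstein domain with a Weinstein stop. Let $\fSh(X)$ be the category of microsheaves of spectra on its relative skeleton \cite{NS}. Each critical handle of the domain or of the stop has a microstalk functor, and we call the corepresenting objects \emph{cocores}. They compactly generate $\fSh(X)$. Write $\cW(X;\Sp)$ for the smallest stable subcategory containing them. With integer coefficients this recipe recovers twisted complexes over the wrapped Fukaya category, up to passing to the opposite category \cite{GPS3}.

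\begin{definition}\label{def:enlargement}
A \emph{flexible enlargement} of $X$ is a framed sector obtained from $X$ by finitely many of the following moves, the framing being extended at each step:
\begin{enumerate}
\item a stabilization or a Weinstein homotopy;
\item attaching a subcritical handle to the domain or to the stop;
\item attaching to the stop a critical handle whose Legendrian core is loose in the complement of the rest of the skeleton of the stop.
\end{enumerate}
\end{definition}

In terms of the sector itself, move (3) attaches a subcritical handle and then a critical handle along a loose sphere.

\begin{theorem}\label{thm:main}
Let $X_0$ and $X_1$ be framed Weinstein sectors, of any dimensions. If $\cW(X_0;\Sp)$ and $\cW(X_1;\Sp)$ are equivalent, then $X_0$ and $X_1$ have contractible flexible enlargements that are equivalent in $\Wein$.
\end{theorem}

None of the moves changes $\fSh$, so this is a converse to the invariance of the category. Loose handles can be avoided when the equivalence respects the generators.

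\begin{theorem}\label{thm:crit}
Let $X_0^{2n_0}$ and $X_1^{2n_1}$ be framed Weinstein manifolds, where $X_i$ has no handles of index $n_i-1$. Suppose that an equivalence $\cW(X_0;\Sp)\simeq\cW(X_1;\Sp)$ matches their cocores bijectively, up to shifts. Then $X_0\simeq X_1$ in $\Weincrit$.
\end{theorem}

We also obtain a form of the conjecture of \cite{LST} at the level of objects.

\begin{corollary}\label{cor:P}
Let $X$ be a framed Weinstein sector of dimension at least $10$, and let $P$ be a finite set of primes acting invertibly on $\cW(X;\Sp)$. Then $X$ and $X[P^{-1}]$ have flexible enlargements that are equivalent in $\Wein$.
\end{corollary}

\subsection{Sheaves classify stabilized Legendrians}
Let $V_n=J^1\R^n=\R^{2n+1}$. The stabilization $\Lambda\times\R^k\subset V_{n+k}$ of a Legendrian $\Lambda\subset V_n$ is its product with the zero section. Let $\cC(\Lambda)$ be the category of sheaves of spectra microsupported on $\Lambda$, modulo constant sheaves. It has a microlocalization functor to the category $\msh(\Lambda)$ of twisted local systems on $\Lambda$. A regular homotopy of Legendrians identifies the categories $\msh$ at its two ends. Section~\ref{sec:background} gives details.

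\begin{theorem}\label{thm:closed}
Let $\iota_0,\iota_1\colon L\to V_n$, $n\ge1$, be Legendrian embeddings of a closed manifold, with images $\Lambda_0,\Lambda_1$. The following are equivalent.
\begin{enumerate}
\item For some $k$, there is a contactomorphism $\psi$ of $V_{n+k}$ that carries $\Lambda_0\times\R^k$ onto $\Lambda_1\times\R^k$ and satisfies $\psi\circ(\iota_0\times\id)=\iota_1\times\id$ near $L\times0$.
\item There are a regular homotopy from $\iota_0$ to $\iota_1$ and an equivalence $\cC(\Lambda_0)\simeq\cC(\Lambda_1)$ covering the resulting identification $\msh(\Lambda_0)\simeq\msh(\Lambda_1)$.
\end{enumerate}
\end{theorem}

A \emph{disk tangle} is a finite union of disjoint Legendrian disks that are cylindrical at infinity (Definition~\ref{def:tangle}). For these the formal data disappear.

\begin{theorem}\label{thm:disks}
Let $T_0,T_1\subset V_n$ be disk tangles. Some contactomorphism of some $V_{n+k}$ carries $T_0\times\R^k$ onto $T_1\times\R^k$ if and only if there is an equivalence $\cC(T_0)\simeq\cC(T_1)$ matching the microstalk functors of the components bijectively, up to shifts.
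\end{theorem}

\subsection{Examples}

\begin{example}
If $T$ is a single disk, such as a long Legendrian knot, then $\cC(T)$ is the category of modules over the endomorphism ring of the object corepresenting the microstalk. By Theorem~\ref{thm:disks}, this one $E_1$-ring spectrum is a complete stable invariant of $T$.
\end{example}

\begin{example}
Let $X$ be framed and obtained from a ball by attaching one critical handle. By Theorem~\ref{thm:crit}, the endomorphism ring spectrum of the cocore determines $X$ as an object of $\Weincrit$.
\end{example}

\begin{example}
Loose handles cannot be dropped from Theorem~\ref{thm:main}. Both $\CC^n$ and the flexibilization of $T^*S^n$ have zero category. They are distinguished in $\Weincrit$ by $H^n(X^{2n},\partial X)$, where $\partial X$ is the sectorial boundary, because this group is unchanged by stabilization and by subcritical handles.
\end{example}

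\subsection{Proof outline}
A \emph{copy} of a Legendrian $S$ in a Legendrian $Y$ is a way of seeing the front of $S$ as a slice of the front of $Y\times\R^k$, after an isotopy. A copy gives a contact embedding of pairs, and also a functor from sheaves on $Y$ to sheaves on $S$.

Suppose $S$ is obtained from an initial piece by appending the trace of a regular homotopy. Theorem~\ref{thm:real} says that a copy of the initial piece extends over $S$ whenever its functor does, and uniquely so once the extended functor is fixed. This supplies (T1) and (T2). Uniqueness follows from existence in one more dimension, and existence reduces to a single crossing of two sheets.

Extending the functor over a crossing amounts to factoring a certain natural transformation. We describe stalks by generating functions. By Kuo's wrapping theorem \cite{Ku}, the factorization is then represented, after finitely much wrapping, by a stable homotopy class of a pair of superlevel sets. Adding squares turns this class into an embedded disk, and a handle attached along the disk performs the crossing. This is the step that requires the sphere spectrum.

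The doubling construction of \cite{Gu,NS} puts each of our Legendrians in the required form, with an initial piece that depends only on formal data. Finally, flexible handles convert any framed Weinstein sector into the sector of a disk tangle, with a prescribed list of generators.

\begin{remark}[Scope]
We do not bound the number of stabilizations, and we do not treat sectors without a framing. We also do not compute the mapping spaces of $\Weincrit$, so the universal property conjectured in \cite{LST} is not proved here. All spectral categories in this paper are microlocal, and we make no comparison with Floer homotopy theory.
\end{remark}

\subsection{Conventions}
Categories are $\infty$-categories, and sheaves take values in spectra. The parts of microlocal sheaf theory \cite{KS,GKS,GS} that we use hold with these coefficients; see \cite{JT,Ku,NS}. Contact embeddings preserve coorientations. Contact isotopies start at the identity, and one is \emph{positive} if its Hamiltonian is nonnegative.

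\subsection*{Outline}
Section~\ref{sec:background} collects background. Section~\ref{sec:copies} introduces copies and proves (T3). Section~\ref{sec:probes} develops the generating functions, and Section~\ref{sec:real} uses them to prove (T1) and (T2). We classify Legendrians in Section~\ref{sec:leg} and sectors in Section~\ref{sec:wein}.

\section{Microlocal and Liouville background}\label{sec:background}

\subsection{Tangles and their sheaves}
We use coordinates $(x,p,z)$ and the form $dz-p\,dx$ on $V_N$. We identify $V_N$ with the subset $\{\tau>0\}$ of the cosphere bundle of the \emph{front space} $\R^N_x\times\R_z$, where $\tau$ is dual to $z$.

\begin{definition}\label{def:tangle}
A properly embedded Legendrian in $V_N$ is \emph{bounded} if $p$ and $z$ are bounded on it. It is a \emph{tangle} if, in addition, there is a rectangle $K=\prod[a_i,b_i]$ such that $p_i$ vanishes on it whenever $x_i$ lies in some neighborhood of $\R\setminus(a_i,b_i)$. If the interior of an interval $I$ contains all its heights $z$, we call $K\times I$ a \emph{box} for the tangle. A \emph{disk tangle} is a tangle whose part over $K$ is a finite union of disks.
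\end{definition}

Let $\cT$ be Tamarkin's category: sheaves on the front space, modulo those microsupported in $\{\tau\le0\}$. For closed $Y\subset V_N$, let $\cC(Y)\subset\cT$ consist of the objects whose microsupport meets $V_N$ inside $Y$. Pullback identifies $\cC(Y)$ with $\cC(Y\times\R^k)$.

A Legendrian immersion carries a locally constant sheaf of categories $\msh$, whose stalks are the category of spectra \cite{NS}. Its global sections are transported along regular homotopies. For an embedded Legendrian there is a microlocalization functor $\cC(Y)\to\msh(Y)$. Evaluating at a point gives a microstalk functor, well defined up to shift.

Consider a family $\phi^m$ of contact isotopies of $V_N$, with $m\in\R^k$. The family of Hamiltonians, read as one function on $V_{N+k}$, generates the \emph{suspension} of the family. It carries $Y\times\R^k$ to the \emph{trace} of the Legendrians $\phi^m_1(Y)$. Traces of families of Legendrian immersions are defined in the same way locally.

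We use four published results.
\begin{enumerate}
\item[(F1)] \cite{GKS}; see also \cite{Ku}. A compactly supported contact isotopy $\phi_u$ acts on sheaves by equivalences that move microsupports by $\phi_u$, and does so in families. Restriction to $u=0$ identifies sheaves microsupported in the trace of $\phi_u(Z)$ with sheaves microsupported in the closed set $Z$. A positive isotopy gives a continuation map $F\to\phi_1F$, whose cone is microsupported in the support of the isotopy.
\item[(F2)] \cite[Theorem 1.16]{GS}. Let $G$ be a sheaf on $M\times\R^l$. Suppose that, locally over $M$ and outside a compact subset of $\R^l$, the $M$-component of each covector in $SS(G)$ is bounded by a constant times its $\R^l$-component. Then both pushforwards of $G$ to $M$ obey the microsupport estimate for proper maps.
\item[(F3)] \cite[Theorem 1.2]{Ku}; see also \cite[Section 6.2]{KSZ}. Let $\Omega$ be an open subset of a cosphere bundle. The left adjoint to the inclusion of sheaves with no microsupport in $\Omega$ is $G\mapsto\colim_w wG$. The colimit is filtered, and runs over positive isotopies $w$ compactly supported in $\Omega$.
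\item[(F4)] \cite[Section 7]{NS}, after \cite{Gu}. Let $\prec\;\subset V_1$ be the cusp $(t,p_t,z)=(w^2,w,\tfrac23w^3)$. For a closed Legendrian $\Lambda$ and small $\epsilon>0$, microlocalization is fully faithful on those sheaves over $\{t<\epsilon\}$ that are microsupported on $\Lambda\times\!\prec$ and vanish for $t<0$.
\end{enumerate}

\begin{remark}[Cut-offs]\label{rem:cutoff}
Several isotopies below, such as suspensions, are not compactly supported but move the Legendrian with bounded speed. We cut them off outside a large compact set without comment. This does not change the resulting Legendrian over a given compact part of the front space. It does not change the sheaves there either, since interpolating between two cut-offs gives a family of sheaves with no microsupport in the direction of the parameter.
\end{remark}

\begin{lemma}\label{lem:rep}
If $Y$ is bounded, then $\cC(Y)$ is identified with the category of sheaves that are microsupported on $Y$ and vanish for $z\gg0$. These sheaves are right orthogonal to those microsupported in $\{\tau\le0\}$.
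\end{lemma}

\begin{proof}
The right orthogonal maps isomorphically to $\cT$. It consists of the sheaves $F$ with $SS(F)\subset\{\tau\ge0\}$ whose pushforward along $z$ vanishes \cite{GS}. If $F$ lies in $\cC(Y)$, then it is constant in $z$ for $z\gg0$, and the pushforward is its value there. So $F$ vanishes for $z\gg0$.

Since $p$ is bounded on $Y$, the part of $SS^\infty(F)$ in $\{\tau=0\}$ is open in $SS^\infty(F)$. By involutivity it is invariant under translation in $z$, so it is empty. Conversely, a sheaf as in the statement has vanishing pushforward.
\end{proof}

We always use these representatives. We also need invariance under contactomorphisms with no condition at infinity.

\begin{lemma}\label{lem:inv}
Every contactomorphism of $V_N$ is the end of a contact isotopy $\psi_u$. Any such isotopy induces equivalences $\cC(Y)\simeq\cC(\psi_1Y)$. If $Y$ is Legendrian, the equivalence covers the transport of $\msh$ along $\psi_u(Y)$.
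\end{lemma}

\begin{proof}
For the first claim, translate so that the origin is fixed and conjugate by the dilations $(x,p,z)\mapsto(sx,sp,s^2z)$. As $s\to0$ we reach the conformal symplectic group, which is connected.

Exhaust $V_N$ by balls $U_j$, and let $\cT(U_j)$ be the quotient of $\cT$ by the objects with no microsupport in $U_j$. The quotient functors preserve colimits, have fully faithful left adjoints, and are jointly conservative. Hence $\cT=\lim_j\cT(U_j)$.

Cutting off $\psi$ away from the trajectories of $\overline U_j$ gives, by (F1), an equivalence $\cT(U_j)\simeq\cT(\psi_1U_j)$. Two cut-offs differ by an isotopy supported away from $\psi_1U_j$. Such an isotopy is a quotient of two positive ones with the same property, so continuation maps identify its action on $\cT(\psi_1U_j)$ with the identity. We may therefore pass to the limit. The remaining claims are local on $V_N$, so they follow from the compactly supported case.
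\end{proof}

\subsection{The sector of a disk tangle}\label{sec:dictionary}
We pass freely between sectors and stopped domains, and between homotopies of a stop and homotopies of its sector \cite{El,GPS1,GPS2,LST}.

The category $\fSh$ is unchanged by stabilization, Weinstein homotopy and subcritical handles \cite{NS}. A homotopy that is constant near a cocore disk preserves the corresponding microstalk. Deleting a critical handle passes to the subcategory on which its microstalk vanishes. The microstalk along a loose disk always vanishes: a zigzag gives three composable maps of stalks whose two consecutive composites are invertible, so all three are invertible. Thus the moves of Definition~\ref{def:enlargement} preserve $\fSh$.

Let $T\subset V_N$ be a disk tangle with box $K\times I$. The sector $T^*K\times\CC_{\mathrm{Re}\ge0}$ corresponds to the stopped domain $(B^{2N+2},B^{2N})$. Its boundary at infinity is a Darboux ball, which we view as a large compact piece of $J^1K$. Let $\bX(T)$ be the sector obtained by adding a stop along $T$. It has the following properties.
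\begin{enumerate}
\item[(X1)] $\bX(T\times\R)$ is the stabilization of $\bX(T)$.
\item[(X2)] The relative skeleton is $K\times I$, with a free top face, together with the cone on $T$. Hence $\fSh(\bX(T))=\cC(T)$. The stalk at a point off the front is the microstalk dual to the cotangent fiber at that point.
\item[(X3)] As a stopped domain, $\bX(T)$ is $(B^{2N+2},F)$, where $F$ is $B^{2N}$ with one critical handle for each disk of $T$. Conversely, every stopped ball whose stop is a ball with critical handles arises in this way.
\end{enumerate}
For the converse in (X3), remove a standard neighborhood of the $0$-handle of the stop. The cores of the other handles become Legendrian disks in a Darboux ball, with boundary on its dividing set. An isotopy moves this boundary link into the part of the dividing set lying over one face of $K$, and the disks then form a tangle.

\section{Copies of one Legendrian in another}\label{sec:copies}

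In this section we define the geometric morphisms that will realize functors, and show that mutually inverse ones give a contactomorphism.

Fix a bounded Legendrian $Y$. A \emph{stable isotopy} of $Y$ is a compactly supported contact isotopy $\phi$ of the space $V_N$ containing some stabilization $Y\times\R^k$. We write $Y_\phi=\phi_1(Y\times\R^k)$, and $F_\phi\in\cC(Y_\phi)$ for the image of $F\in\cC(Y)$.

\begin{definition}
Let $S\subset V_n$ be a bounded Legendrian and $M$ a rectangle in its front space. A \emph{copy of $S$ in $Y$ over $M$} is a pair $(\phi,e)$. Here $\phi$ is a stable isotopy of $Y$, and $e$ is a smooth map from a neighborhood of $M$ to the front space of $V_N$, such that:
\begin{enumerate}
\item $e$ preserves the coordinate $z$;
\item $e$ is transverse to the front projection of $Y_\phi$;
\item pulling back covectors maps the fiber product diffeomorphically onto the part of $S$ over that neighborhood.
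\end{enumerate}
We identify a copy with its stabilization, formed by suspending the constant family $\phi$ and replacing $e$ by $(e,0)$. A \emph{homotopy} is a smooth path of copies.
\end{definition}

Let $\Sh_S(M)$ denote the sheaves on the interior of $M$ that are microsupported on $S$. A copy defines a functor
\[
\cC(Y)\to\Sh_S(M),\qquad F\mapsto e^*F_\phi .
\]
A homotopy gives sheaves microsupported on $S\times[0,1]$, and so identifies the functors at its two ends.

\begin{definition}
A \emph{realization} of a functor $\Phi\colon\cC(Y)\to\Sh_S(M)$ is a copy together with an isomorphism between its functor and $\Phi$. We write $\Real(M;\Phi)$ for the set of homotopy classes of realizations.
\end{definition}

A copy of a tangle means a copy over a box $K\times I$. The choice of $K$ does not matter, because we can precompose $e$ with a retraction. In each argument we fix one interval $I$, large enough for all tangles involved. Every tangle has a \emph{tautological} copy in itself, with $\phi$ trivial and $e$ the inclusion.

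\subsection{Straightening}
A copy of a tangle $S\subset V_n$ is \emph{straight} if $e(x,z)=(x,0,z)$ and $Y_\phi$ agrees with $S\times\R^{N-n}$ over a neighborhood of $K\times0\times I$.

\begin{lemma}\label{lem:straight}
Every copy of a tangle is homotopic to a straight one. Homotopic straight copies are, after stabilization, homotopic through straight copies.
\end{lemma}

\begin{proof}
Write $e=(e_0,z)$. Add $n$ variables and use the homotopy $(e_0,ux,z)$, $u\in[0,1]$. This makes $e$ an embedding.

Next we make $e$ preserve vertical lines. The field $e_*\partial_z$ is positive on the covectors of $Y_\phi$, because $S\subset\{\tau>0\}$. Extend it to a field $\nu$ that has the same property, satisfies $dz(\nu)=1$, and equals $\partial_z$ outside a compact set. Let $\theta_u$ be the diffeomorphism of the front space that is the identity for $z\ll0$ and carries $\partial_z$ to $(1-u)\partial_z+u\nu$. It preserves $z$.

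The Legendrians $\theta_u^{-1}(Y_\phi)$ stay in $V_N$, and only a compact part of them moves. So they come from a compactly supported contact isotopy, and together with $\theta_u^{-1}e$ they form a homotopy of copies. At its end $e(x,z)=(e_1(x),z)$, with $e_1$ an embedding of $K$. A compactly supported isotopy of $\R^N$ now makes $e_1$ standard.

Let $w$ be the coordinates normal to $K$. For small $w$, the slices of $Y_\phi$ over a neighborhood of $K\times\{w\}\times I$ are embedded and $C^\infty$-close to $S$. They avoid the heights $\partial I$, so this part of $Y_\phi$ may be modified separately from the parts above and below it. Replace it by its pullback under
\[
(x,w)\mapsto\bigl(x,\,(1-u\beta_1(x)\beta_2(w/\epsilon))\,w\bigr),
\]
where $\beta_1$ and $\beta_2$ are bump functions equal to $1$ near $K$ and near $0$. For small $\epsilon$, each new slice is again close to $S$, hence embedded. So this is a compactly supported Legendrian isotopy. It fixes the slice $w=0$, and at $u=1$ the copy is straight.

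All these steps work with a parameter. The extra variables $ux$ are needed only at parameter values where the copy is not yet straight, and a loop of embeddings $e_1$ is contractible in high codimension. The remaining steps leave a straight copy straight. This proves the second claim.
\end{proof}

\subsection{Composition and contact embeddings}
An \emph{embedding of pairs} $(V_N,S)\to(V_N,Y)$ is a contact embedding $j$ with $j^{-1}(Y)=S$. We omit the factors $\R^k$ from the notation.

\begin{construction}\label{con:comp}
Let $c=(\phi,e)$ be a straight copy of $S$ in $Y$. Choose a diffeomorphism $\sigma$ from $\R^{N+1}$ onto an open rectangle over which $Y_\phi=S$. We take $\sigma$ to be a product of increasing functions of the coordinates, equal to the identity near $K\times0\times I$. Its lift $\hat\sigma$ is an embedding of the pair $(V_N,S)$ in itself, and is isotopic to the identity through such embeddings. Put
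\[
j_c=\phi_1^{-1}\circ\hat\sigma\colon(V_N,S)\to(V_N,Y).
\]
Let $c'=(\phi',e')$ be a copy of $S'$ in $S$, with the same $N$. Define a copy of $S'$ in $Y$ by
\[
c\circ c'=\bigl(\hat\sigma\phi'\hat\sigma^{-1}\circ\phi,\ \sigma\circ e'\bigr),
\]
where $\hat\sigma\phi'\hat\sigma^{-1}$ is extended by the identity.
\end{construction}

Composition respects homotopies and restrictions of $c'$, and the tautological copy is a unit up to homotopy. The composite of two realizations realizes the composite functor. Composition commutes with stabilization, up to a change of cut-offs. If $c'$ is straight and the two boxes agree, then $c\circ c'$ is straight and we may take $j_{c\circ c'}=j_cj_{c'}$.

\begin{proposition}\label{prop:mazur}
Let $S_0,S_1\subset V_n$ be tangles. Let $c$ be a straight copy of $S_0$ in $S_1$, and $c'$ a straight copy of $S_1$ in $S_0$. Suppose both composites are homotopic to tautological copies. Then, for large $N$, there is a contactomorphism of pairs $(V_N,S_0)\to(V_N,S_1)$. On any given compact set, it can be made to agree with any given embedding of pairs isotopic to $j_c$.
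\end{proposition}

\begin{proof}
This is Mazur's argument. By Lemma~\ref{lem:straight}, for large $N$ both $j_{c'}j_c$ and $j_cj_{c'}$ are isotopic to the identity through embeddings of pairs. The Hamiltonian of an isotopy of embeddings of pairs vanishes on the Legendrian, and so does any cut-off of it. Hence isotopy extension holds for pairs, on compact sets.

Let $a_0$ be isotopic to $j_c$, and let $C_0$ be compact. Since $j_{c'}a_0$ is isotopic to the identity, there is an embedding $b_0$ isotopic to $j_{c'}$ with $b_0a_0=\id$ on $C_0$. Choose a compact set $C_0'\supset a_0(C_0)$. In the same way, find $a_1$ isotopic to $j_c$ with $a_1b_0=\id$ on $C_0'$. Then $a_1=a_0$ on $C_0$.

Continue with $C_1\supset b_0(C_0')$, and so on, choosing the sets so that the interiors of both sequences exhaust $V_N$. The $a_i$ and the $b_i$ are eventually constant on every compact set. Their limits are mutually inverse contactomorphisms of pairs.
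\end{proof}

\section{Generating functions for stalks}\label{sec:probes}

Fix a bounded Legendrian $Y\subset V_N$. The goal of this section is to describe the stalks of the sheaves $F_\phi$ by functions, and to realize natural transformations out of these stalks by handles. Replacing a moving Legendrian by a function of more variables is the method of Chekanov and Chaperon \cite{Che,Cha}.

\subsection{Probes}

\begin{definition}
A \emph{probe} is a function $g(y)$ of $y=(x,v)\in\R^N\times\R^l$ that is obtained from some $h-C|x|^2$, with $h\in\R$ and $C>0$, by finitely many of the following operations:
\begin{enumerate}
\item adding plus or minus the square of a new variable;
\item adding a compactly supported function;
\item replacing $g$ by
\begin{equation}\label{eq:step}
\omega\bigl(x,\xi,\,g(x+q,v)-\xi\cdot q\bigr).
\end{equation}
Here $\xi,q\in\R^N$ are new variables, $\omega(x,\xi,\zeta)-\zeta$ has compact support, and $\partial_\zeta\omega>0$.
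\end{enumerate}
In a \emph{family} $g_m$, the number $h$, the added functions and the $\omega$ depend smoothly on a parameter $m$ in a compact manifold.
\end{definition}

Performing the same operations with $h=0$, zero added functions and $\omega=\zeta$ gives a nondegenerate quadratic form $Q$. It is a direct sum $\bigoplus Q_i$, with one summand for the initial form and one for each operation of type (1) or (3). Let $d(g)$ be the number of positive squares in $Q$. By induction on the operations, $g-Q$ and $\partial_mg$ are bounded, and
\begin{equation}\label{eq:tame}
dg=\sum_i\rho_i\,dQ_i+O(1),\qquad |\partial_vg|\ge c|v|-C'(1+|x|),
\end{equation}
where $c>0$ and the functions $\rho_i$ lie between positive constants. In particular, $|dg|$ grows linearly.

We say that $g$ \emph{meets} $Y$ at the points of $j^1g\cap(Y\times\R^l)$. By \eqref{eq:tame} these lie in a compact set. A family is \emph{transverse} if $(m,y)\mapsto j^1g_m(y)$ is transverse to $Y\times\R^l$. Its \emph{front} is the set of $m$ for which $g_m$ meets $Y$.

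Let $\pi$ forget $v$, and put
\[
U_g=\{z<g\},\qquad\cK_g=\pi_!\Sp_{U_g}[l],\qquad P_g(F)=\Gamma(U_g,\pi^*F)=\Hom(\cK_g,F).
\]
The stalk of $\cK_g$ at $(x,z)$ is $\Sigma^\infty_+\{v:g(x,v)>z\}$. So adding a negative square does not change $\cK_g$. Adding a positive square suspends it, up to a constant sheaf. By Lemma~\ref{lem:rep}, neither operation changes $P_g[d(g)]$ on $\cC(Y)$. We call this the Thom isomorphism.

For a transverse family, the $P_{g_m}(F)$ are the stalks off the front of a sheaf $P_g(F)$ on the parameter space. Since $\tau\ge0$ on $SS(F)$, integrating first in $z$ replaces $U_g$ by the graph of $g$. On the graph, covectors of the microsupport have the form $\tau(dg-p\,dx)$ with $p$ bounded, so (F2) applies. Thus $P_g(F)$ is microsupported on the Legendrian lying over the front. Along a path on which $g$ is nondecreasing, its structure maps are the restrictions.

\begin{lemma}\label{lem:convert}
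Let $g_m$ be a transverse family of probes and $h(m)$ a smooth function. There is a family $\psi^m$ of stable isotopies of $Y$ with the following properties. The points of $Y_{\psi^m}$ over $(0,h(m))$ correspond to the points where $g_m$ meets $Y$. The map $m\mapsto(0,m,h(m))$ is transverse to the front projection of the trace, and the pullback of $F_\psi$ along it is $P_g(F)[d(g)]$.
\end{lemma}

\begin{proof}
Multiply $g_m-h(m)-Q$ by a cut-off function equal to $1$ on a very large ball. The first condition in \eqref{eq:tame} is convex and $g_m-Q$ is bounded, so this changes neither the meeting points nor the sheaf. The vertical shear by the compactly supported function $h(m)+Q-g_m$ now carries $U_{g_m}$ to $U_{h(m)+Q}$.

Write $Q(y)=\frac12y\cdot Ay$, and consider the contact flow
\[
R_u(y,p,z)=\bigl(y-uA^{-1}p,\ p,\ z-\tfrac u2\,p\cdot A^{-1}p\bigr).
\]
For $u>0$ it carries $j^1(h+Q/u)$ onto the fiber over $(0,h)$. Let $\psi^m$ be the shear followed by $R_u$, $0\le u\le1$. The geometric claims follow.

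It remains to compute the action of $R_1$ on a sheaf $G$ that has bounded microsupport and vanishes for $z\gg0$, possibly depending on parameters. Pull $G$ back along
\[
(\nu,y,z,y')\mapsto\bigl(y+\nu y',\,z+Q(y')\bigr),
\]
and push forward along $y'$. By (F2), the result is microsupported in the trace of $R_{\nu^2}(SS^\infty G)$. At $\nu=0$ it is $G[-d(g)]$, by the Thom isomorphism. By (F1), at $\nu=1$ it is $R_1G[-d(g)]$. Restricting to $(0,h(m))$ gives the claim.
\end{proof}

\subsection{Wrapping}
A \emph{wrapping} is a positive isotopy compactly supported in $V_N\setminus Y$.

\begin{lemma}\label{lem:wrap}
Let $g$ be a family of probes and $w$ a wrapping. There is a homotopy of families $g^{w,u}$, nondecreasing in $u\in[0,1]$, such that:
\begin{enumerate}
\item $g^{w,0}$ is $g$ plus a quadratic form in new variables, up to a change of fiber coordinates;
\item $g^{w,u}$ meets $Y$ at the same points as $g$, and is independent of $u$ near them;
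\item $\cK_{g^{w,u}}\simeq w_u\cK_{g^{w,0}}$, and the inclusions of the sets $U$ induce the continuation maps.
\end{enumerate}
\end{lemma}

\begin{proof}
By subdividing $w$ and iterating, we may assume that it is $C^2$-small. Write $w_u(x_0,p_0,z_0)=(x_1,p_1,z_1)$ and $q=x_0-x_1$. Then
\[
(x,\xi,\zeta)=(x_1,\ p_0,\ z_0-p_0\cdot q)
\]
are coordinates on $V_N$. Define $\omega_u(x,\xi,\zeta)=z_1$. This equals $\zeta$ off the support of $w$.

Let $H\ge0$ be the Hamiltonian and $e^f$ the conformal factor. The contact condition reads
\[
d\omega=p_1\,dx+e^f(d\zeta-\xi\,dx+q\,d\xi)+H\,du .
\]
Define $g^{w,u}$ by \eqref{eq:step}. The displayed formula shows that it is nondecreasing in $u$. It also shows that its fiberwise critical points generate the image under $w_u$ of the set generated by $g$. This proves (2).

For (1), write $g(x+q,v)=g(x,v)+q\cdot b$ and substitute $\xi-b$ for $\xi$. For (3), the second estimate in \eqref{eq:tame} allows us to use (F2). So the sheaves $\cK_{g^{w,u}}$ form a family microsupported in the trace of the isotopy, and (F1) applies.
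\end{proof}

We write $g^w=g^{w,1}$. The homotopy identifies $P_{g^w}[d(g^w)]$ with $P_g[d(g)]$.

For the rest of this section, suppose that near the closure of
\[
O=\{|x|<1,\ |z|<1\}
\]
the front of $Y$ is the single sheet $z=0$. The center and size of $O$ play no role. On $O$, a sheaf $F\in\cC(Y)$ is a map $F_+\to F_-$ from its stalk above the sheet to its stalk below. For any sheaf $G$ put
\[
\mu(G)=\Gamma_c\bigl(\{|x|<1\}\times(-1,0],\,G\bigr)[N+1].
\]
This functor preserves colimits and kills sheaves that are constant in $z$. On $\cC(Y)$ it is the microstalk $\operatorname{cofib}(F_+\to F_-)$.

For a probe $g$, define subsets of $\{|x|<1\}\times\R^l$ by
\[
A_g=\{g>0\}\subset A'_g=\{g>-1\}.
\]
Integration in $z$ and Poincar\'e duality give $\mu(\cK_g)=\Sigma^\infty A'_g/A_g$, where the quotient is the homotopy cofiber. Applying $\mu$ to morphisms $\cK_g\to F$ therefore defines a map to the spectrum of natural transformations of functors on $\cC(Y)$:
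\[
\theta\colon\Sigma^\infty A'_g/A_g\to\Nat(P_g,\mu).
\]

\begin{lemma}\label{lem:classes}
The maps $\theta$ induce an equivalence
\[
\colim_w\ \Sigma^{d(g)-d(g^w)}\,\Sigma^\infty A'_{g^w}/A_{g^w}\ \simeq\ \Nat(P_g,\mu).
\]
Consequently, after wrapping and adding positive squares, any natural transformation from $P_g$ to a shift of $\mu$ is represented by a map $(D^k,\partial D^k)\to(A',A)$. Likewise, any path between two transformations so represented is represented by a homotopy of such maps.
\end{lemma}

\begin{proof}
Let $G=\colim_ww\cK_g$. By (F3) for $\Omega=V_N\setminus Y$, the class of $G$ in $\cC(Y)$ corepresents $P_g$. Since $SS(G)\subset\{\tau\ge0\}$, the sheaf $G$ differs from its representative in Lemma~\ref{lem:rep} by a sheaf constant in $z$. Yoneda's lemma gives
\[
\Nat(P_g,\mu)=\mu(G)=\colim_w\mu(w\cK_g).
\]
Lemma~\ref{lem:wrap} identifies the terms. The colimit is filtered, so points and paths come from a finite stage.

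Adding $i$ positive squares replaces $A$ and $A'$, up to homotopy, by their joins with $S^{i-1}$. These are $(i-2)$-connected. By homotopy excision and Freudenthal's theorem, $\pi_j(A',A)\to\pi_j^s(A'/A)$ is then an isomorphism for $j\le2i-4$. The degrees we need are $i$ plus a constant, so they lie in this range for large $i$.
\end{proof}

\subsection{Attaching handles}
Suppose that $g$ does not meet the sheet in $O$. This says that $0$ is a regular value of $g$ on $\{|x|<1\}$. A \emph{core} is an embedding $\kappa$ of the disk $\{|a|\le2\}\subset\R^k$ in $\{|x|<1,\ -1<g<\frac12\}$ such that $g\circ\kappa$ is a positive smooth multiple of $|a|^2-1$.

\begin{lemma}\label{lem:cores}
After adding $k+1$ negative squares, any family of maps $(D^k,\partial D^k)\to(A'_{g_m},A_{g_m})$ is homotopic to a family of cores.
\end{lemma}

\begin{proof}
We may assume that the maps $\kappa$ are smooth, are defined on $|a|\le2$, and send $1\le|a|\le2$ into $A$. Choose a positive smooth multiple $\ell$ of $|a|^2-1$ with $-1<\ell<\min(g\circ\kappa,\frac12)$. The choices form a nonempty convex set, so this can be done in families. Fix an embedding $\iota$ of the disk in $S^k\subset\R^{k+1}$. Then
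\begin{equation}\label{eq:core}
a\mapsto\bigl(\kappa(a),\ \sqrt{g(\kappa(a))-\ell(a)}\;\iota(a)\bigr)
\end{equation}
is an embedding on which the new probe equals $\ell$. Scaling the second component to zero gives the homotopy.
\end{proof}

\begin{construction}\label{con:handle}
A core has tubular coordinates $(a,b)$, with $|a|<2$ and $|b|<1$, in which $g=\gamma\cdot(|a|^2-1)$ with $\gamma>0$. We take this neighborhood inside $\{|x|<1,\ -1<g<\frac12\}$. Such coordinates can be carried along any path of probes and cores.

Fix nonincreasing cut-off functions $\eta$ and $\chi$, equal to $1$ near $[0,1]$ and near $0$, and supported in $[0,2)$ and $[0,1)$, respectively. Fix a diffeomorphism $\vartheta\colon\R\to(-\infty,1)$ that is the identity on $(-\infty,\frac12]$. For $\lambda\in[0,1]$ put
\[
G_\lambda=\vartheta\left(\gamma\cdot\Bigl(|a|^2-1+2\lambda\,\frac{\eta(|a|)\,\chi(|b|)}{1+|b|^2}\Bigr)\right),
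\]
and extend by $g$.
\end{construction}

The probes $G_\lambda$ increase from $G_0=g$, and the moving part of their graphs stays in $O$. The only critical point at level $0$ in $\{|x|<1\}$ occurs at $\lambda=\frac12$, $a=b=0$, and it is nondegenerate. So the path meets the sheet once, transversally. Its other meeting points with $Y$ are those of $g$.

\begin{lemma}\label{lem:triangle}
There is a fiber sequence of functors on $\cC(Y)$, natural in families,
\[
P_{G_1}\longrightarrow P_g\xrightarrow{\ \theta(\kappa)\ }\mu[-k].
\]
\end{lemma}

\begin{proof}
We have $U_{G_1}=U_g\cup(U_{G_1}\cap O)$, so by Mayer--Vietoris we may compute in $O$. The sections of $F$ over $U_g\cap O$ are $F_+^{A}\times_{F_-^{A}}F_-^{A'}$. This spectrum sits in a fiber sequence
\[
F_+^{A'}\to F_+^{A}\times_{F_-^{A}}F_-^{A'}\to\operatorname{Map}(A'/A,\mu F),
\]
whose second map is adjoint to $\theta$. Passing from $g$ to $G_1$ leaves $A'$ unchanged and attaches to $A$ the cell $\kappa$. The claim follows from the cofiber sequence $S^k\to A'/A_g\to A'/A_{G_1}$.
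\end{proof}

\section{Realization of functors}\label{sec:real}

Call the last base coordinate $t$. A \emph{movie} is a tangle $S\subset V_n$ that, over a neighborhood of $\{t\ge0\}$, is the trace of a compactly supported regular homotopy of Legendrians $\Lambda_t$ in $V_{n-1}$, with $\Lambda_0$ embedded. No further condition is imposed for $t<0$. Let $M$ be a box for $S$, and let $M_{\le a}$ be its part where $t\le a$. The goal of this section is the following h-principle.

\begin{theorem}\label{thm:real}
Let $S$ be a movie, $Y$ a bounded Legendrian, and $\Phi\colon\cC(Y)\to\cC(S)$ a functor. Then restriction
\[
\Real(M;\Phi)\longrightarrow\Real(M_{\le0};\Phi)
\]
is a bijection.
\end{theorem}

\subsection{A single crossing}
Let $B\subset J^1\R_s$ be the Legendrian whose front consists of the graphs $z=z_0$ and $z=\beta(s)$. Here $\beta$ is nondecreasing, is constant near $s\le0$ and near $s\ge1$, and crosses $z_0$ transversally at $s=\frac12$. Let $[0,1]\times J$ be a box for $B$. We call $\{0\}\times J$ its \emph{edge}.

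\begin{proposition}\label{prop:crossing}
Let $Y\subset V_N$ be bounded. Suppose that near $\{0\}\times J$ its front consists of two horizontal sheets, at heights $\beta(0)$ and $z_0$. Let $\Psi\colon\cC(Y)\to\Sh_B([0,1]\times J)$ be a functor whose restriction to the edge is identified with $F\mapsto F|_{0\times J}$.

Then there is a family of stable isotopies $\psi^{(s,z)}$ of $Y$, trivial for $s$ near $0$, whose suspension together with the map $(s,z)\mapsto(0,(s,z),z)$ is a copy of $B$. This copy realizes $\Psi$, extending the identification on the edge.
\end{proposition}

\begin{proof}
Change coordinates so that the sheets lie at heights $-2$ and $0$, $J=[-3,1]$, and the description of the front holds near $\{|x|\le1\}\times J$. Then $O$ and $\mu$ refer to the upper sheet.

Put $g_h=h-C|x|^2$ for $h\in J$. Since $p$ is bounded on $Y$, for large $C$ this family meets $Y$ only at $x=0$ and $h\in\{-2,0\}$. The same holds with $C/u$ in place of $C$, for $0<u\le1$. So the flow $R_u$ of Lemma~\ref{lem:convert} identifies the sheaf $P_g(F)$ with $F|_{0\times J}$. Denote its three stalks by
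\[
P_{\rm top}\to P_{\rm mid}\to P_{\rm bot}.
\]

\emph{Step 1: the algebraic datum.} For $-1<h<0$, the set $A_{g_h}$ is empty and $A'_{g_h}$ is contractible. The origin therefore defines a transformation $c\colon P_{\rm mid}\to\mu$. As in Lemma~\ref{lem:triangle}, its fiber is $P_{\rm top}$.

A sheaf microsupported on $B$ is a cartesian square formed by its stalks in the four regions. Three of the corners are given on the edge. The remaining data of $\Psi$ are thus a transformation $c_0\colon P_{\rm bot}\to\mu$, whose fiber is the fourth corner, and a path from the composite $P_{\rm mid}\to P_{\rm bot}\to\mu$ to $c$.

\emph{Step 2: disks.} Apply Lemma~\ref{lem:classes} to $c_0$ at $h=-3$, and to the path at $h=-\frac12$. Use one wrapping and one set of positive squares for the whole family, and keep the name $g_h$ for the result. It is still increasing in $h$. By Lemma~\ref{lem:wrap}(2), for $h$ near $0$ there are linear coordinates near the origin in which
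\[
g_h=h+|a'|^2-|b'|^2,\qquad a'\in\R^d,\quad d=d(g).
\]
The same formula holds throughout the wrapping homotopy.

Fix a small $\delta>0$. The homotopy is nondecreasing and starts at $h+Q$. Hence at $h=-\delta$ the image of the class defining $c$ is represented by a small disk $\kappa_1$ in the $a'$-plane. We now have a map
\[
\kappa_0\colon(D^d,\partial D^d)\to(A'_{g_{-3}},A_{g_{-3}})
\]
representing $c_0$. We also have a homotopy from $\kappa_0$ to $\kappa_1$ in the larger pair for $g_{-\delta}$, representing the path.

Form a path of pairs $(g_{h(\sigma)},\kappa_\sigma)$, $\sigma\in[0,1]$, as follows. First increase $h$ from $-3$ to $-\delta$, keeping $\kappa_0$ fixed. Then keep $h$ fixed and follow the homotopy. Convert the $\kappa_\sigma$ into cores by Lemma~\ref{lem:cores}, including the new variables in $b'$.

At the end of the path we may take $\kappa_1(a)=\sqrt{\delta+r^2}\,a$ and $\ell=(\delta+r^2)(|a|^2-1)$. The square root in \eqref{eq:core} is then $r$. Letting $r$ decrease to $0$, we may assume that the path of cores ends at $a'=\sqrt\delta\,a$, $b'=0$.

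\emph{Step 3: a two-parameter family.} Give the last core the tubular coordinates
\[
a'=\sqrt{\delta(1+|b|^2)}\;a,\qquad b'=\sqrt\delta\;b,
\]
and carry them back along the path. Construction~\ref{con:handle} gives probes $G_{\sigma,\lambda}$. At $\sigma=1$ we have $\gamma=\delta(1+|b|^2)$, so for small $\delta$
\[
G_{1,\lambda}=g_{-\delta}+2\delta\lambda\,\eta\chi .
\]
Continue the family by increasing $h$ from $-\delta$ to $1$ in
\[
g_h+2\delta\lambda\,\varrho(h)\,\eta\chi ,
\]
where the cut-off $\varrho$ is $1$ for $h\le\delta$ and $0$ for $h\ge2\delta$.

Inside the tubular neighborhood, these last functions are positive where $|a|>1$. Where $|a|\le1$ their only critical point is the origin, since $\chi$ is nonincreasing. So they meet the upper sheet exactly along the segment $h=-2\delta\lambda$.

We have built a transverse family over a rectangle. Its side $\lambda=0$ is the family $g_h$, reparametrized. Its front consists of two arcs. One is the line $h=-2$. The other starts on that side at $h=0$, follows the segment above, and then runs back along $\lambda=\frac12$. The arcs cross once, transversally.

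\emph{Step 4: the copy and its functor.} Apply Lemma~\ref{lem:convert}. Along the side $\lambda=0$ attach a collar that undoes first the reparametrization, then the wrapping homotopy, and then the flow $R_u$. The front is a product on this collar, and the isotopies are trivial at its outer end.

Embed $[0,1]\times J$ in the parameter space so that the edge is this outer end and the two arcs pull back to the front of $B$. In Lemma~\ref{lem:convert}, use the coordinate $z$ of $[0,1]\times J$ as the height. The coorientations agree with those of $B$ on the edge, hence everywhere. So we have a copy of $B$ of the required form.

The collar identifies $P_g[d]$ with $F|_{0\times J}$. This is the identification used in Steps 1 and 2, because the Thom isomorphism for the added variables holds for every value of $\nu$ in the proof of Lemma~\ref{lem:convert}. The handle at the origin is constant during the wrapping homotopy, so it identifies the cofiber of $P_{\rm top}\to P_{\rm mid}$ with $\mu$ as in Step 1.

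Finally apply Lemma~\ref{lem:triangle} to the family over $\sigma$. It shows that the fourth corner of our square is the fiber of $\theta(\kappa_0)=c_0$, and that the square commutes by the path $\theta(\kappa_\sigma)$. These are the data of $\Psi$.
\end{proof}

\subsection{Normal form for movies}
A \emph{standard crossing} is a regular homotopy, for $t\in[a,b]$, of the following kind. There is a ball $D$ with center $x_0$ such that the front in $D\times J$ consists of the two graphs
\[
z=z_0,\qquad z=\beta\bigl(\lambda(t)\chi(x)\bigr),
\]
and nothing else moves. The bump function $\chi$ is radial about $x_0$ and supported in the interior of $D$. It has a nondegenerate maximum $1$, and no other critical point where it is positive. The function $\lambda$ goes from $0$ to $1$, is constant near $a$ and $b$, and has $\lambda'>0$ where $0<\lambda<1$.

\begin{lemma}\label{lem:normal}
Let $S$ be a movie that is stationary near a time $a\ge0$. After an isotopy compactly supported in $\{t>a\}$, its part over $t\ge a$ is a concatenation of traces of isotopies and of standard crossings, stationary near the junctions.
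\end{lemma}

\begin{proof}
A small perturbation makes the regular homotopy generic. It then has finitely many double points, at distinct times. At each, the branches are transverse in the contact plane and cross with nonzero speed. Any deformation through such homotopies is an isotopy of the trace. So we may drag each crossing along any path of Legendrians with exactly one such double point.

The symplectic group is connected and acts transitively on pairs of transverse Lagrangians. Using this and the Morse lemma, we make the two branches the graphs of $z_0$ and $z_0-|x-x_0|^2$, where the second is the branch that rises relative to the other. By general position, no other point of the Legendrian lies over $(x_0,z_0)$. Now deform the second graph near $x_0$ to that of $\beta(\frac12\chi(x))$, keeping it strictly below $z_0$ away from its nondegenerate maximum. This is the singular slice of a standard crossing.
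\end{proof}

\subsection{Proof of Theorem \ref{thm:real}}

\begin{proof}[Surjectivity]
A realization over $M_{\le0}$ is defined slightly beyond $t=0$, where the slices are embedded. Reparametrizing $t$ there, we may assume it is given over $M_{\le a}$, where $S$ is stationary near $a>0$.

An isotopy from $S$ to $S'$ that is compactly supported in $\{t>0\}$ gives a copy of each in the other. These copies realize the equivalence of (F1), and are homotopic to tautological ones over $M_{\le0}$. By Construction~\ref{con:comp} we may therefore replace $S$ by $S'$. By Lemma~\ref{lem:normal}, it is enough to extend a realization from $M_{\le a}$ to $M_{\le b}$ in two cases. Let $S^a$ be the tangle obtained by stopping the movie at time $a$. By Lemma~\ref{lem:straight} we may assume that the given realization is a straight copy $(\phi,e)$ of $S^a$.

\emph{Case 1: $[a,b]$ is the trace of an isotopy.} Extend it to an ambient isotopy, follow this by its reverse after time $b$, and suspend. This gives a copy of $S^b$ in $S^a$, by an isotopy supported in $\{t>a\}$. Compose it with $(\phi,e)$. The isomorphism with $\Phi$ extends, since $\Sh_S(M_{\le b})\to\Sh_S(M_{\le a})$ is an equivalence by (F1).

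\emph{Case 2: $[a,b]$ is a standard crossing.} Restricting $\Phi$ to $\{x_0\}\times[a,b]\times J$ gives a functor $\Psi$ to sheaves on $B$. Apply Proposition~\ref{prop:crossing} to $Y_\phi$, at the base point $(x_0,a,0)$. Extend the family $\psi^{(s,z)}$ to all $z$ by a retraction, and follow $\phi$ by its suspension. The resulting Legendrian has two new base coordinates $m=(s,z)$. For $s$ near $0$ it is a stabilization of $Y_\phi$.

Choose three auxiliary maps.
\begin{itemize}
\item A cut-off $k(z)$ is supported in the interior of $J$, and equals $1$ near all heights of $B$.
\item A map $\rho(x,z)$ equals $x$ outside a compact subset of the interior of $D\times J$. It maps $D\times J$ to $D$, sends $x_0\times J$ to $x_0$, and equals $x_0$ on $\operatorname{supp}\chi\times\operatorname{supp}k$.
\item A nondecreasing function $r(t)$ equals $t$ until the stationary interval around $a$, and equals $a$ for $t\ge a$.
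\end{itemize}
Define
\[
E(x,t,z)=\bigl(\rho(x,z),\ r(t),\ 0;\ \ m=(\lambda(t)\chi(x)k(z),\,z);\ \ z\bigr).
\]
Where $\lambda\chi k$ vanishes, $E$ pulls back the front of $S^a$, because the sheets in $D\times J$ are horizontal. Elsewhere $E$ factors through the copy of $B$, and the region where $k\ne1$ contributes no front. So $E$ is a copy of $S$ over $M_{\le b}$. Over $M_{\le a}$ it is linearly homotopic to $e$, by a homotopy that fixes the edge $\{(x_0,a)\}\times J$.

It remains to glue the isomorphisms with $\Phi$. Cover $M_{\le b}$ by two open sets. The first is $D\times(a-\epsilon,b]\times J$. There the front consists of two transverse hypersurfaces with all strata contractible, so sheaves are the same as sheaves on $B$. The second is the complement of $D'\times[a,b]\times J'$, for slightly smaller closed $D'$ and $J'$. There the front is stationary for $t\ge a$, so sheaves are the same as on $M_{\le a}$. For the same reason, sheaves on the intersection are sheaves on the edge. Hence
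\[
\Sh_S(M_{\le b})\simeq\Sh_S(M_{\le a})\times_{\Sh_B(\mathrm{edge})}\Sh_B([0,1]\times J).
\]
Our isomorphisms on the two factors agree on the edge, so they glue.
\end{proof}

\begin{proof}[Injectivity]
Let $c_0,c_1$ be realizations over $M$ with homotopic restrictions. Choose a homotopy $(\phi^s,e^s)$ over $M_{\le0}$, for $s\in\R$, that is the restriction of $c_0$ for $s\le-\frac12$ and of $c_1$ for $s\ge\frac12$. Suppose $S$ is stationary for $t\ge t_1-1$. Choose a function $a(s)$ that equals $0$ for $|s|\le1$, equals $t_1$ for $|s|\ge2$, and has nonzero derivative in between.

The suspension of $\phi^s$, with the map given by $e^s$ and the coordinate $s$, is a copy of $S\times\R_s$ over $\{t\le a(s)\}$. Indeed, where $a(s)>0$ we can use all of $c_0$ or $c_1$. This copy realizes the pullback of $\Phi$.

Take $t'=t-a(s)$ as the time coordinate. The slice of $S\times\R$ at $t'\ge0$ is the trace of $s\mapsto\Lambda_{t'+a(s)}$. These slices form a compactly supported regular homotopy. The slice at $t'=0$ is embedded: where $a'\ne0$ it is a reparametrization of $S$, and where $a'=0$ the Legendrian $\Lambda_{a(s)}$ is embedded. So $S\times\R$ is a movie for the time $t'$.

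By surjectivity, our realization extends up to homotopy over a box containing $M\times[-3,3]$. Restricting the extension to $M\times\{s\}$ gives a path of realizations of $\Phi$. Its ends are homotopic to the restrictions of the suspension to $s=\pm3$. Contracting the family $\phi^s$ to its value at either end shows that these are homotopic to the stabilizations of $c_0$ and $c_1$.
\end{proof}

\section{Classification of Legendrians}\label{sec:leg}

In this section we prove Theorems~\ref{thm:closed} and~\ref{thm:disks}. Both reduce to the following statement.

\begin{proposition}\label{prop:rigid}
Let $S_0,S_1\subset V_n$ be movies that agree over a neighborhood of $\{t\le0\}$ and are stationary near $t=0$. Let $\Phi\colon\cC(S_1)\to\cC(S_0)$ be an equivalence commuting with restriction to $\{t<0\}$. Then for large $N$ there is a contactomorphism of pairs $(V_N,S_0)\to(V_N,S_1)$. It can be taken to be the identity near any given compact subset of $(S_0\cap\{t<0\})\times0$.
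\end{proposition}

\begin{proof}
Over $M_{\le0}$, the tautological copy of $S_1$ is also a copy of $S_0$. By hypothesis it realizes $\Phi$. By Theorem~\ref{thm:real}, it extends up to homotopy to a realization $c$ of $\Phi$, which we take to be straight. Choose an inverse of $\Phi$ compatibly with restriction, and obtain a straight copy $c'$ of $S_1$ in $S_0$ in the same way.

The composite $c'\circ c$ realizes the identity functor. Over $M_{\le0}$ it is homotopic, as a realization, first to $c'$ and then to the tautological one. By the injectivity in Theorem~\ref{thm:real}, it is homotopic to the tautological copy over $M$. The same holds for $c\circ c'$, so Proposition~\ref{prop:mazur} applies.

For the last claim, apply Lemma~\ref{lem:straight} to the homotopy between $c$ and the tautological copy over $M_{\le0}$. It shows that near the given compact set, $j_c$ is isotopic to the inclusion through embeddings of pairs. Extend this isotopy, and use the last sentence of Proposition~\ref{prop:mazur}.
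\end{proof}

\subsection{Folding a tangle into a movie}

\begin{construction}\label{con:fold}
Let $T\subset V_n$ be a tangle. Choose $f\colon\R^n\to[0,\infty)$, proper on $T$, with the following property. Near each point where $f>0$, there is a coordinate $x_i$ with $\partial_if\ne0$ and with $p_i=0$ on $T$. For example, $f$ may be a sum of functions of the $x_i$ that vanish on $[a_i,b_i]$ and grow outside it.

The strict contactomorphism
\[
(t,p_t,z)\mapsto\bigl(t^2-p_t,\ t,\ z-tp_t+\tfrac23t^3\bigr)
\]
carries $T\times\R$ onto $T\times\!\prec$. Follow it by the base diffeomorphism $t\mapsto t+f(x)$. The resulting \emph{fold} $\widetilde T$ is parametrized by $T\times\R_w$, with
\[
t=f+w^2,\qquad p_t=w,\qquad p=p_T-w\,df,\qquad z=z_T+\tfrac23w^3 .
\]
\end{construction}

The function $t$ is proper on $\widetilde T$, and its critical set is $\{f=0,\ w=0\}$. So the slices for $t>0$ form a regular homotopy of closed Legendrians.

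Consider a double point of a slice. If $f>0$ there, then comparing the coordinates $p_i$ shows that the two values of $w$ agree, and hence that the two points agree. So $f=0$, and $\frac43t^{3/2}$ is the length of a Reeb chord of the compact Legendrian $T\cap\{f=0\}$. The slices are therefore embedded for small and for large $t$.

At such times we can make the homotopy stationary by suspending an ambient isotopy. Do so near some small time $\epsilon>0$ and for all large times, and then translate $\epsilon$ to $0$. This gives a movie $S$, and a contactomorphism of pairs
\[
(V_{n+1},T\times\R)\cong(V_{n+1},S).
\]
By Lemma~\ref{lem:inv}, $\cC(S)\simeq\cC(T)$ compatibly with microlocalization.

\subsection{Proof of Theorem \ref{thm:disks}}
Necessity is Lemma~\ref{lem:inv}. For sufficiency, we may assume $n\ge1$. Number the components of both tangles according to the given bijection.

By compactly supported isotopies, arrange that the $j$th component of each tangle agrees with the zero section near $(x_j,0,0)$. Here the $x_j$ are distinct points in the interior of a common rectangle $K$. This normalizes the microstalk functors. Changing the isotopy near the $j$th point by a loop of Lagrangian planes shifts the $j$th microstalk by the Maslov index of the loop. So we may assume that the equivalence matches the normalized microstalks exactly.

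Fold both tangles, using a function $f$ that vanishes exactly on $K$. The critical set of $t$ is a union of disks. We now perturb it to a finite set.

Choose a function $f'$ on $V_n$ that equals $|x-x_j|^2$ near $(x_j,0,0)$. We require that on a neighborhood of the disks in $T_i$ it have no other critical points, and increase along a vector field along which $f$ does not decrease. Flow for a short time $\delta$ by a compactly supported contact Hamiltonian equal to $-f'p_t$ near the critical set. The function $t$ on the fold becomes $t+\delta f'+O(\delta^2)$ there. Its only critical points are now the marked points, and near them the front is exactly
\[
z=\pm\tfrac23\bigl(t-\delta|x-x_j|^2\bigr)^{3/2}.
\]

Use the same $\delta$ for both tangles. The two folds then agree for small $t$, where they consist of these disjoint caps. Convert them to movies as above, with $\epsilon$ in that range. The restriction to the caps of an object of $\cC(S_i)$ is zero outside them and constant inside each. It is thus determined functorially by the microstalks. So the equivalence commutes with restriction to $\{t<0\}$, and Proposition~\ref{prop:rigid} applies. \qed

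\subsection{Proof of Theorem \ref{thm:closed}}
Assume (2), and take the regular homotopy $\iota_u$ to be generic. Fold $T_i=\Lambda_i\times\R_y$ using $f=y^2$. For small $t$, the fold lies in a small neighborhood of $\Lambda_i\times0$, where it is the product of $\Lambda_i$ with a fixed Legendrian.

Choose functions $y_u$ on $L$ that vanish for $u=0,1$ and separate the two preimages of each double point. For small $\eta$, the maps
\[
L\times[-\eta,\eta]\to V_{n+1},\qquad(l,y)\mapsto\bigl(\iota_u(l),\ y+y_u(l),\ p_y=0\bigr)
\]
are Legendrian embeddings. By the neighborhood theorem, this isotopy extends to a compactly supported contact isotopy of $V_{n+1}$. We may arrange that near $\Lambda_0\times0$ its end is the product of the identity of $T^*\R$ with a strict identification of standard neighborhoods of $\Lambda_0$ and $\Lambda_1$.

Apply the stabilization of this isotopy to $\widetilde T_0$. It preserves $t$, and the result agrees with $\widetilde T_1$ for small $t$, as a parametrized Legendrian. The induced identification of $\msh$ is the transport along $\iota_u$.

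Convert both folds to movies. A sheaf on the common initial piece is constant in $y$ when $t-y^2$ is fixed. So that piece has the same category as $\Lambda_1\times\!\prec$ near its cusp. By (F4), an equivalence that commutes with microlocalization also commutes with restriction to the initial piece. This piece contains $L\times0$, so Proposition~\ref{prop:rigid} gives (1).

Conversely, assume (1), and join $\psi$ to the identity. This gives a regular homotopy of $L\times D^k$ from $\iota_0\times\id$ to $\iota_1\times\id$. Lemma~\ref{lem:inv} gives an equivalence covering the transport along it. The map $U(n)\to U(n+k)$ is $2n$-connected, and $\dim(L\times[0,1])\le2n$. By the h-principle for Legendrian immersions \cite{Gr}, the regular homotopy can therefore be deformed, relative to its ends, to the stabilization of a regular homotopy of $L$. This gives (2). \qed

\section{Classification of Weinstein sectors}\label{sec:wein}

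In this section we deduce the remaining results from Theorem~\ref{thm:disks}. By the \emph{cocores} of a disk tangle $T$ we mean the objects of $\cC(T)$ corepresenting the microstalks of its components. Lists of cocores are always considered up to shifts.

\subsection{Converting sectors into tangles}

\begin{proposition}\label{prop:totangle}
Let $X$ be a framed Weinstein sector with cocores $D_1,\dots,D_r$. There is a disk tangle $T$ such that $\bX(T)$ is a flexible enlargement of $X$, and the equivalence $\fSh(X)\simeq\cC(T)$ carries $D_1,\dots,D_r$ to the cocores of $T$. If $X^{2n}$ is a Weinstein manifold without $(n-1)$-handles, no loose handles are needed.
\end{proposition}

\begin{proof}
Let $X^{2n}$, $n\ge1$, be presented by the stopped domain $(W,H)$. Then $X\times T^*D^3$ is presented by $(W\times B^6,F)$, where
\[
F=(W\times T^*S^2)\cup(H\times T^*D^3)
\]
has dimension $2N$ with $N=n+2$. Give $S^2$ two cells. The critical handles of $F$ then correspond to those of $W$ and $H$, and have the same microstalks.

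The domain $W\times B^6$ has handles of index at most $n$. Using the framing, attach handles of index at most $n+1$ to make it contractible, so that the framing extends. These handles are subcritical, and by general position they avoid the stop. A contractible flexible domain of dimension at least $6$ is Weinstein homotopic to the standard ball \cite{CE}. So we may assume that the stopped domain is $(B^{2N+2},F)$. The contact structure is trivial on the complement of a point of $S^{2N+1}$, and this trivializes $TF$.

Order the handles of $F$ by index, and let $F_{\rm sub}$ be the subcritical part. Attach abstract Weinstein handles to $F_{\rm sub}$ to make it contractible, so that the trivialization extends. We choose the attaching spheres disjoint from those of the critical handles of $F$, and we attach the new critical handles along a loose link \cite{CE,Mu}. Call the union of the new handles $E$. Then $F_{\rm sub}\cup E$ is Weinstein homotopic to a ball.

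We claim that the embedding of $F$ in $S^{2N+1}$ extends to $F\cup E$. Since the trivialization extends, Gromov's h-principle \cite{Gr} gives isotropic immersions of the new cores, with the required germs along their boundaries and the required normal framings. The cores have dimension at most $N$. So generically they are embedded, and disjoint from each other and from the skeleton of $F$. Insert a loose chart in each core of dimension $N$. After shrinking $F$ by its Liouville flow, the neighborhood theorem for isotropic submanifolds extends the hypersurface along these cores.

Thus $(B^{2N+2},F\cup E)$ is a flexible enlargement of $X$. After a Weinstein homotopy, its stop is a ball with the original $r$ critical handles attached. Now apply (X3) and (X2).

If $H$ is empty and $W$ has no $(n-1)$-handles, then $F$ has no $(N-1)$-handles. In that case $E$ can be chosen subcritical.
\end{proof}

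\subsection{Adding a generator}
The next step is in the spirit of \cite{La}, where flexible handles are used to change the generators of a wrapped Fukaya category.

\begin{proposition}\label{prop:generator}
Let $T$ be a disk tangle with cocores $D_1,\dots,D_r$, and let $D$ lie in the stable subcategory they generate. There is a disk tangle $T'$ such that $\bX(T')$ is a flexible enlargement of $\bX(T)$, and whose cocores are $D_1,\dots,D_r,D$.
\end{proposition}

\begin{proof}
After an isotopy, the front of each component has an isolated horizontal piece. We may use it as the sheet of Section~\ref{sec:probes}.

We first find a probe $g$ that does not meet $T$ and has $P_g\simeq\Hom(D,-)$ up to shift. For $D=0$, take $h-C|x|^2$ with $h$ large. In general, $D$ is obtained from $0$ by finitely many cones on maps from shifts of the $D_j$. So suppose that $g$ represents an object $D'$, and consider a map $D_j[a]\to D'$. This is a natural transformation from $P_g$ to a shift of the $j$th microstalk. By Lemmas~\ref{lem:classes} and~\ref{lem:cores}, it is represented by a core after wrapping and adding squares. The probe $G_1$ of Construction~\ref{con:handle} does not meet $T$, and by Lemma~\ref{lem:triangle} it represents the cone.

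By Lemma~\ref{lem:convert}, after a stable isotopy of $T$, a shift of $D$ corepresents the stalk at a point off the front. By (X2), this object corresponds to the cotangent fiber at that point. The boundary of the fiber avoids the stop. If we forget the stop, the fiber is a standard Lagrangian disk in the ball. It is therefore the cocore of the critical handle in a cancelling pair, for a Weinstein structure reached by a homotopy that is constant near the fiber.

With this structure on the ball, the stopped domain has cocores $D_1,\dots,D_r,D$. Apply Proposition~\ref{prop:totangle} to it.
\end{proof}

\subsection{Converting contactomorphisms into equivalences}

\begin{proposition}\label{prop:tosector}
If a contactomorphism $\psi$ of $V_N$ carries a disk tangle $T_0$ onto a disk tangle $T_1$, then $\bX(T_0)\simeq\bX(T_1)$ in $\Wein$.
\end{proposition}

\begin{proof}
View $V_N$ as the complement of a point in $\partial_\infty\CC^{N+1}$. Remove a thin neighborhood of $T_i$ from a large Darboux ball in $V_N$. The resulting compact domain is the boundary at infinity of a subsector of $\CC^{N+1}$ that models $\bX(T_i)$. Enlarging the ball and shrinking the neighborhood gives trivial inclusions of these sectors, and the domains exhaust $V_N\setminus T_i$.

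We can therefore choose such domains $\Omega_0,\Omega_0'$ for $T_0$ and $\Omega_1,\Omega_1'$ for $T_1$ with
\[
\psi(\Omega_0)\subset\Omega_1\subset\psi(\Omega_0')\subset\Omega_1',
\]
each in the interior of the next. Join $\psi$ to the identity and cut off the isotopy. This shows that $\psi$ agrees near $\Omega_0'$ with the end of a contact isotopy of the sphere. Extend that isotopy to a Hamiltonian isotopy of $\CC^{N+1}$, and use it to move the two sectors for $T_0$.

Enlarging the compact parts of the sectors in turn by the Liouville flow, we obtain sectorial inclusions
\[
\bX_0\subset\bX_1\subset\bX_0'\subset\bX_1' .
\]
Both composites of two consecutive maps are trivial inclusions, hence equivalences in $\Wein$ \cite{LST2}. By the two-out-of-six property, all three maps are equivalences.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
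The given equivalence extends to $\fSh(X_0)\simeq\fSh(X_1)$, since the cocores are compact generators. Identify these two categories. The cocores of each sector lie in the stable subcategory generated by those of the other.

Apply Proposition~\ref{prop:totangle} to $X_0$. Then apply Proposition~\ref{prop:generator} once for each cocore of $X_1$. Do the same with the roles reversed. We obtain disk tangles $T_0$ and $T_1$ such that $\bX(T_i)$ is a contractible flexible enlargement of $X_i$. The cocores of both tangles are given by the same list, namely the cocores of $X_0$ together with those of $X_1$.

Stabilize the tangles to a common dimension. By Theorem~\ref{thm:disks}, further stabilizations of them are contactomorphic. By Proposition~\ref{prop:tosector} and (X1), $\bX(T_0)\simeq\bX(T_1)$ in $\Wein$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
The lists of cocores already match, so Proposition~\ref{prop:generator} is not needed. Proposition~\ref{prop:totangle} uses only stabilizations, Weinstein homotopies and subcritical handles. These give equivalences in $\Weincrit$ \cite[Section 2]{LST}. Hence $X_0\simeq\bX(T_0)\simeq\bX(T_1)\simeq X_1$.
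\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:P}]
By construction \cite{LS,LST}, there is a Weinstein structure homotopic to that of $X$ from which $X[P^{-1}]$ is obtained by deleting critical handles. Their cocore disks are copies of a disk $D_p\subset T^*D^n$, for $p\in P$, placed near the original cocores $C$. The corresponding objects are $C\otimes M_p$, where $M_p$ is the finite spectrum defined by $D_p$.

By \cite{LS,GPS3}, the homology of $M_p$ is $\mathbb Z/p$ in a single degree. So $M_p$ is a shift of the Moore spectrum, and $C\otimes M_p=0$ because $p$ is invertible. Deleting these handles therefore does not change the category $\cW$ of that Weinstein structure, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
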